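# Branch points of area-minimizing submanifolds cannot be perturbed away

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that branch points of area-minimizing integral currents can survive all small perturbations of the metric. In every sufficiently large dimension $d$ and codimension $c$, there are open sets of Riemannian metrics in which every minimizer in a given homology class has singular points whose tangent cone is a plane of multiplicity two. These points form a set of dimension at least $d-p$, where $p$ is independent of $d$ and $c$. The same holds for the Euclidean Plateau problem on an open set of smooth unknotted spheres. The proof uses no local model. It rests on a topological obstruction carried by the sublevel sets of the frequency function.

## 1. Introduction

Federer and Fleming [FF] showed that each integral homology class of a closed Riemannian manifold contains an integral current of least area. Almgren [Alm], and later De Lellis and Spadaro [DS3, DS4], proved the following.

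> *An area-minimizing integral current is a smooth submanifold with multiplicities, away from a closed set of codimension at least two in the current.*

The difficulty of this theorem lies in the **branch points**, also called flat singular points. These are the singular points at which some tangent cone is a plane of higher multiplicity, such as the origin of $\{w^2=z^3\}\subset\mathbb C^2$. Dimension reduction bounds the set of all other singular points. The frequency function and the center manifold were invented to deal with branch points.

White [Pr, Problem 5.16] asked whether the singularities of minimizers disappear in generic metrics, and Yau raised a similar question (see [Li2]). They do disappear for two-dimensional currents [Wh], where the branch points are excluded by Moore's theorem [Mo]. They also disappear for hypersurfaces of dimension at most ten [CMSW]. Liu [Li1] showed that in general they do not.

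> *In dimension at least five and codimension at least three, and in a few lower cases, there are open sets of metrics in which all minimizers in a given class are singular.*

The singularities in [Li1] come from transverse double points, following Lawlor [La], and from the cone over $\mathbb{CP}^2$. The mod $2$ sequel [Li2] uses the cone over $\mathbb{RP}^2$. Recent work on singular stationary submanifolds [CLW, MP] also starts from nonflat cones of multiplicity one. This leaves open the part of White's question that matters most for regularity theory.

**Question 1.** Are area-minimizing integral currents free of branch points in generic metrics?

We show that the answer is no. As in [Li1], $d$ denotes the dimension and $c$ the codimension, and metrics carry the $C^\infty$ topology.

**Definition 1.1.** Let $0<\alpha<1$. We write $\operatorname{Sing}_\alpha T$ for the set of interior **singular** points $q$ of $T$ at which, in a coordinate chart, there is a $d$-plane $P$ through $q$ such that

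- the unique tangent cone of $T$ at $q$ is $P$ with multiplicity two;
- $\operatorname{dist}(z,P)\le C|z-q|^{1+\alpha}$ for all $z\in\operatorname{Supp}T$ near $q$.

This does not depend on the chart, and all these points are branch points.

**Theorem 1.** *For every $\alpha\in(0,1)$ there are integers $p,d_0,c_0$ with the following property. Let $d\ge d_0$ and $c\ge c_0$. Let $M^{d+c}$ be a closed connected manifold, and let $0\ne[\Sigma]\in H_d(M,\mathbb Z)$ be represented by a connected embedded oriented submanifold. Then there is a nonempty open set $\Omega_{[\Sigma]}$ of smooth metrics on $M$ such that, for every $g\in\Omega_{[\Sigma]}$, every $g$-area-minimizing integral current $T\in[\Sigma]$ satisfies*
$$\mathcal H^{d-p}(\operatorname{Sing}_\alpha T)>0 .$$

**Theorem 2.** *For the same $\alpha,p,d,c$, there is a nonempty open set of smooth unknotted embeddings $S^{d-1}\to\mathbb R^{d+c}$ such that every area-minimizing integral current $T$ bounded by one of them satisfies $\mathcal H^{d-p}(\operatorname{Sing}_\alpha T)>0$.*

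Thus no generic regularity theorem valid in all dimensions and codimensions can reduce the study of minimizers to tangent cones of multiplicity one. Some restriction on $d$ and $c$ is necessary, by White's theorem and because minimizing hypersurfaces have no branch points.

### 1.1. Plan of our proof

Near a plane of multiplicity two, a minimizer resembles the graph of a two-valued function $\{u+v,u-v\}$, where $v$ takes values in $\mathbb R^n/\pm1$. If the frequency of $v$ about a point stays above $1+\alpha$ at every scale, the two sheets become tangent there. We force such a point to exist in three steps.

1. **The functions of low frequency form a noncontractible space.** We measure frequency by a Gaussian Rayleigh quotient. A Hankel operator attaches to each function of low frequency a vector space whose dimension is bounded independently of $d$ and $c$. Since $-1$ acts trivially on $\mathbb R^n/\pm1$, this is incompatible with contractibility. We obtain an essential $(p-1)$-sphere of functions of low frequency.
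2. **The essential sphere occurs inside one Dirichlet minimizer.** It appears as the family of views of that minimizer from the points of the boundary of a $p$-disc.
3. **Nearby area minimizers have a branch point over the disc.** Otherwise the frequency drops at some scale over every point of the disc. The views at those scales would then contract the sphere.

Several ingredients are borrowed. The Gaussian frequency goes back to Poon [Po]. Step 2 uses the principle that harmonic functions in high dimension behave like solutions of the heat equation (see [Da]). The group in Step 1 plays the role of an obstruction in the topological period–index problem (see [AW]). The convexity estimate in Step 3 is a variant of the planar frequency monotonicity of Krummel and Wickramasekera [KW].

### 1.2. Overview of the paper

Section 2 collects definitions and cited results. Sections 3, 4 and 5 carry out the three steps. Section 6 produces the open sets of metrics and boundaries. Section 7 finishes the proofs and discusses what remains open.

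## 2. Basic definitions

### 2.1. Two-valued functions

We write an unordered pair in $\mathbb R^n$ as $\{u\pm v\}$, with $v\in\mathbb R^n/\pm1$. The map
$$v\longmapsto Y_v=\frac{v\otimes v}{|v|}$$
is a bi-Lipschitz embedding of $\mathbb R^n/\pm1$ onto the cone of nonnegative symmetric matrices of rank at most one. We identify $v$ with $Y_v$. Sobolev norms, differences and weak limits always refer to $Y_v$. We have
$$|v|=|Y_v|=\operatorname{tr}Y_v,\qquad |\nabla v|^2=\tfrac12\big(|\nabla Y_v|^2+|\nabla\operatorname{tr}Y_v|^2\big).\tag{2.1}$$
So the energy of $v$ is a quadratic form in $Y_v$, comparable to $\int|\nabla Y_v|^2$.

Fix a smooth function $\zeta$ with $\zeta(1)=1$ and $\zeta=0$ on $(-\infty,0.8]$. For a symmetric matrix $Z\neq0$ with top eigenvalue $\lambda_1$ and unit eigenvector $e_1$, put
$$\rho(Z)=\zeta(\lambda_1/|Z|)\,\lambda_1\,e_1\otimes e_1,$$
and put $\rho(0)=0$. The eigenvalue is simple wherever the cutoff is nonzero. Hence $\rho$ is a one-homogeneous retraction onto the cone which is smooth away from $0$. It is compatible with the inclusions $\mathbb R^n\subset\mathbb R^{n+1}$.

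**Fact 2.1.** *The map $Z\mapsto\rho\circ Z$ is continuous on $W^{1,2}$, for Lebesgue or Gaussian measure.*

This follows from the chain rule and dominated convergence, since $\nabla Z=0$ almost everywhere on $\{Z=0\}$.

### 2.2. Dirichlet minimizers

For $v:\mathbb R^d\supset U\to\mathbb R^n/\pm1$, let $H(a,t)$ be the mean of $|v|^2$ over $\partial B_t(a)$. The frequency is
$$N(a,t)=\frac{t\int_{B_t(a)}|\nabla v|^2}{\int_{\partial B_t(a)}|v|^2}.$$

**Fact 2.2** ([DS1]).

1. *The pair $\{u\pm v\}$ minimizes the Dirichlet energy if and only if $u$ is harmonic and $v$ is a minimizer. Minimizers are continuous, and are stationary for inner and outer variations.*
2. *A uniformly bounded sequence of minimizers subconverges, locally uniformly and in $W^{1,2}_{\rm loc}$, to a minimizer.*
3. *For a nonzero minimizer $v$ on a connected domain, $H>0$, $t\,\partial_tH=2NH$, and $N$ is nondecreasing in $t$.*

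We write $\mu_{u,v}$ for the measure on $\mathbb R^d\times\mathbb R^n$ given by
$$\int\varphi\,d\mu_{u,v}=\int\big(\varphi(x,u+v)+\varphi(x,u-v)\big)\,dx .$$

### 2.3. Approximating currents by graphs

Points of $\mathbb R^d\times\mathbb R^n$ are written $(x,y)$. We say that a current has **degree two over** $V\subset\mathbb R^d$ if it has no boundary in $V\times\mathbb R^n$ and projects to $2[\![V]\!]$.

The next fact combines [DMS, Theorem 3.2] with [DS3, Theorems 2.4 and 2.6].

**Fact 2.3.** *There are $\eta\in(0,\frac12]$ and $C$ with the following property. Let $\mathcal N\subset\mathbb R^{d+n}$ be a graph of small $C^4$ norm over a subspace containing $\mathbb R^d$, with second fundamental form bounded by $A$. Let $T$ be area-minimizing in $\mathcal N$, of degree two over $B_{1/4}$, with mass at most $\frac52|B_{1/4}|$ there. Suppose $\int|y|^2d\|T\|+A^2\le E$, with $E$ small.*

1. *Over $B_{1/8}$ we have $|y|\le CE^{1/2}$ on $\operatorname{Supp}T$.*
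2. *There is a two-valued $f$ on $B_{1/32}$ with $\operatorname{Lip}f\le CE^\eta$, $|f|\le CE^{1/2}$ and $\int|Df|^2\le CE$. Its graph coincides with $T$, except over a set above which both have mass at most $CE^{1+\eta}$.*
3. *Along a sequence with $E\to0$ and $A^2/E\to0$, the maps $f/E^{1/2}$ subconverge in $L^2$ to a Dirichlet minimizer.*

The following is [DS3, Proposition 3.2], with the parameter there equal to $\delta$. It requires no minimality.

**Fact 2.4.** *Let $T$ be an integral current of degree two over $B_{4s}$, with $|y|\le C\delta$ on its support and mass at most $2|B_{4s}|+C\delta^2$. For small $\delta$ there is a two-valued $f$ on $B_{3s}$ with $|f|\le C'\delta$ and $\operatorname{Lip}f\le C'\delta^{1/2}$, whose graph coincides with $T$ over the complement of a set of measure at most $C'\delta$.*

## 3. The functions of low frequency form a noncontractible space

Fix $\alpha\in(0,1)$ and $\Lambda\in(1+\alpha,2)$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^\infty$, and let
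$$\mathbf H_n=W^{1,2}(\mathbb R^\infty,\gamma;\operatorname{Sym}(n)).$$
This Hilbert space is the closure of the compactly supported smooth functions of finitely many variables.

**Definition 3.1.** For nonzero $v\in\mathbf H_n$ with values in $\mathbb R^n/\pm1$, set
$$\mathcal R(v)=\frac{\int|\nabla v|^2d\gamma}{\int|v|^2d\gamma}.$$
Let $\mathcal G_n=\{v:\mathcal R(v)<\Lambda\}$ and $\mathcal O_n=\{Z\in\mathbf H_n:\rho\circ Z\in\mathcal G_n\}$. A map from a sphere into $\mathcal O_n$ is **essential** if it is not null-homotopic in $\mathcal O_{n'}$ for any $n'\ge n$.

By Fact 2.1, $\mathcal O_n$ is open and retracts onto $\mathcal G_n$. Linear interpolation shows that maps uniformly close to an essential map are essential.

This section proves the following lemma.

**Lemma 3.2.** *There are $p\ge1$, $c_0\ge3$ and an essential map $\mathbf f:S^{p-1}\to\mathcal G_{c_0}$.*

### 3.1. A Hankel operator

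For $v\in\mathcal G_n$, define a self-adjoint operator on $L^2(\gamma;\mathbb R^n)$ by
$$(\mathbf B_v\varphi)(\xi)=\int Y_v\Big(\frac{\xi+\xi'}{\sqrt2}\Big)\varphi(\xi')\,d\gamma(\xi').$$
Since $(\xi+\xi')/\sqrt2$ has law $\gamma$, the map $Y_v\mapsto\mathbf B_v$ is an isometry from $L^2$ into the Hilbert–Schmidt operators. It commutes with the action of $\operatorname O(n)$.

**Lemma 3.3.** *The largest eigenvalue of $\mathbf B_v$ is positive and has multiplicity at most $J=2^{16}$.*

*Proof.* Normalize $\int|v|^2d\gamma=1$ and write $Y=Y_v$, $\mathbf B=\mathbf B_v$. Then $\operatorname{tr}\mathbf B^2=1$.

Let $\xi,\xi',\xi''$ be independent with law $\gamma$. The three variables
$$\frac{\xi+\xi'}{\sqrt2},\qquad\frac{\xi'+\xi''}{\sqrt2},\qquad\frac{\xi''+\xi}{\sqrt2}$$
are jointly Gaussian with pairwise correlation $\frac12$. They therefore have the same joint law as $(\xi+\xi_i)/\sqrt2$, $i=1,2,3$, with $\xi,\xi_1,\xi_2,\xi_3$ independent. Hence
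$$\operatorname{tr}\mathbf B^3=\int\operatorname{tr}W^3\,d\gamma,\qquad\text{where }\ W(\xi)=\int Y\Big(\frac{\xi+\xi'}{\sqrt2}\Big)d\gamma(\xi').$$
The matrix $W$ is nonnegative, and $\int\operatorname{tr}W\,d\gamma=\int|v|\,d\gamma\le1$.

Let $Y=\sum_kY_k$ be the Hermite expansion. Then $W=\sum2^{-k/2}Y_k$ and $\sum\|Y_k\|^2=1$. By (2.1),
$$\sum k\|Y_k\|^2=\int|\nabla Y|^2d\gamma\le2\Lambda.$$
Jensen's inequality gives $\int\operatorname{tr}W^2d\gamma=\sum2^{-k}\|Y_k\|^2\ge4^{-\Lambda}$. By Cauchy–Schwarz,
$$\operatorname{tr}\mathbf B^3\ge\frac{\big(\int\operatorname{tr}W^2d\gamma\big)^2}{\int\operatorname{tr}W\,d\gamma}\ge16^{-\Lambda}\ge2^{-8}.$$
Since $\operatorname{tr}\mathbf B^2=1$, the largest eigenvalue is at least $2^{-8}$, and its multiplicity is at most $2^{16}$. ∎

### 3.2. An extraspecial group

Let $\widetilde G$ be the group acting on $(\mathbb R^2)^{\otimes17}$ generated by the matrices
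$$X_i=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad Z_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$$
in the $i$-th factor, for $1\le i\le17$. It contains $-1$, and $G=\widetilde G/\pm1\cong(\mathbb Z/2)^{34}$.

**Fact 3.4.** *A real representation of $\widetilde G$ on which $-1$ acts as minus the identity has dimension divisible by $2^{17}$.*

Indeed, the $X_i$ permute the $2^{17}$ joint eigenspaces of the $Z_i$ transitively.

All cohomology in this section has coefficients in $\mathbb Z/2$. The ring $H^*(BG)$ is polynomial. Let $e\ne0$ be the product of all nonzero elements of $H^1(BG)$. This class restricts to zero on every proper subgroup of $G$.

For $1\le j\le J$, let $\Gamma_j=(\widetilde G\times\operatorname O(j))/\langle(-1,-1)\rangle$. This group surjects onto $G$ with kernel $\operatorname O(j)$.

**Lemma 3.5.** *There is an integer $m$ such that $e^m$ pulls back to zero in $H^*(B\Gamma_j)$ for all $j\le J$.*

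*Proof.* By Quillen's theorem [Qu, Theorem 7.1], a class in the mod $2$ cohomology of the classifying space of a compact Lie group is nilpotent if it vanishes on all elementary abelian $2$-subgroups. So it suffices to show that no such subgroup of $\Gamma_j$ surjects onto $G$.

If one did, a subgroup of it would map isomorphically onto $G$. The preimage of that subgroup in $\widetilde G\times\operatorname O(j)$ would be the graph of a homomorphism $\widetilde G\to\operatorname O(j)$ sending $-1$ to $-1$. This contradicts Fact 3.4. ∎

### 3.3. Proof of Lemma 3.2

For $n$ divisible by $2^{17}$, let $\widetilde G$ act on $\mathbb R^n$ by copies of its defining representation. The element $-1$ acts trivially on $\mathcal G_n$. So $G$ acts on $\mathcal G_n$, compatibly with increasing $n$.

Suppose the lemma is false. Then every sphere in $\mathcal G_n$ can be contracted in $\mathcal G_{n'}$ for some $n'$. Let $X$ be a finite skeleton of $EG$ of dimension greater than $mJ\deg e$. Extending over one orbit of cells at a time, we obtain an equivariant map $z\mapsto v_z$ from $X$ to some $\mathcal G_n$.

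Let $X_j\subset X$ be the open invariant set on which the $j$-th largest positive eigenvalue of $\mathbf B_{v_z}$ exists and is strictly larger than the rest of the spectrum below it. By Lemma 3.3, the sets $X_1,\dots,X_J$ cover $X$.

Over $X_j$, the eigenvectors of the $j$ largest eigenvalues span a $\widetilde G$-equivariant vector bundle of rank $j$, on which $-1$ acts as minus the identity. The group $\Gamma_j$ acts freely on its orthonormal frame bundle, with quotient $X_j/G$. Thus $X_j/G\to BG$ factors through $B\Gamma_j$ up to homotopy.

By Lemma 3.5, $e^m$ vanishes on each $X_j/G$. Taking relative cup products, $e^{mJ}$ vanishes on $X/G$. But $e^{mJ}\ne0$, and $H^*(BG)\to H^*(X/G)$ is injective in its degree. This is a contradiction. ∎

## 4. Realizing the essential sphere inside a Dirichlet minimizer

Fix $\mathbf f$ as in Lemma 3.2, and fix constants
$$\max\{1+\alpha,\ \max\mathcal R\circ\mathbf f\}<\Lambda_0<\Lambda_1<\Lambda_2<\Lambda_3<\Lambda_4<\Lambda .$$

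### 4.1. Preparing the boundary values

By a partition of unity and Fact 2.1, we may assume that
$$\mathbf f(\omega)=\rho\Big(\sum_i\varphi_i(\omega)Z_i\Big).$$
Here the sum is finite, $\varphi_i\in C_c^\infty(B_2^p)$, and the $Z_i$ are compactly supported smooth functions of finitely many variables.

Choose $p$ coordinates $x'$ on which the $Z_i$ do not depend, and call the remaining coordinates $x''$. For large $d$, write $\mathbb R^d=\mathbb R^p\times\mathbb R^D\subset\mathbb R^\infty$ accordingly, with $D=d-p$. Define
$$F(x',x'')=\rho\Big(\sum_i\varphi_i(x'/L)Z_i(x'')\Big),\qquad\mathbb D=\overline{B^p_L}\times\{0\},\qquad F_a=F(a+\cdot).$$
The function $F$ is bounded and Lipschitz, and it vanishes for $|x'|\ge2L$.

As $L\to\infty$, we have $F_{(L\omega,0)}\to\mathbf f(\omega)$ in $\mathbf H_{c_0}$, uniformly in $\omega$. Fix $L$ so large that the map $a\mapsto F_a$ on $\partial\mathbb D$ is essential and satisfies $\mathcal R(F_a)<\Lambda_0$.

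### 4.2. Views

Put
$$R_d=\sqrt d+d^{1/4},\qquad\vartheta_d=\frac{\sqrt d-d^{1/4}}{R_d},\qquad\psi(\xi)=\min\{1,(R_d-|\xi|)_+\}\quad(\xi\in\mathbb R^d).$$

**Definition 4.1.** The **view** of $v$ from the point $a$ at scale $r$ is
$$\Phi_{a,r}v(\xi)=\psi(\xi)\,v(a+r\xi/R_d).$$
We regard it as an element of $\mathbf H_n$. It depends only on $v|_{B_r(a)}$.

**Lemma 4.2.** *There are numbers $\epsilon_d\to0$ such that every nonzero minimizer $v$ on a neighborhood of $\overline{B_r(a)}\subset\mathbb R^d$ satisfies*
$$(1-\epsilon_d)N(a,\vartheta_dr)\le\mathcal R(\Phi_{a,r}v).$$
*If $N(a,r)\le2$, then also $\mathcal R(\Phi_{a,r}v)\le N(a,r)+\epsilon_d$.*

*Proof.* Rescale so that $a=0$ and $r=R_d$. Test the outer variation with $\psi^2$ times the Gaussian density. This gives
$$\int|\nabla(\psi v)|^2d\gamma=\int N(0,|\xi|)\,\psi^2|v|^2d\gamma+\int|\nabla\psi|^2|v|^2d\gamma .$$
Let $t=\sqrt d-d^{1/4}$. The shell $\{t<|\xi|<R_d-1\}$ has Gaussian measure $1-o(1)$, and $H$ is nondecreasing. Hence
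$$\int\psi^2|v|^2d\gamma\ge(1-o(1))H(0,t),\qquad\int_{|\xi|<t}|v|^2d\gamma\le o(1)H(0,t).$$
The first inequality now follows from the monotonicity of $N$.

If $N(0,R_d)\le2$, then $H(0,R_d)\le\vartheta_d^{-4}H(0,t)$. So the term containing $\nabla\psi$ is $o(1)H(0,t)$, which gives the second inequality. ∎

### 4.3. The Dirichlet problem in high dimension

Let $R=\sqrt d$ and $U=B^p_R\times B^D_R$.

**Lemma 4.3.** *For all large $d$, every minimizer $w:U\to\mathbb R^{c_0}/\pm1$ with boundary values $F$ is nonzero and has the following properties.*

1. *$N(a,1)\le\Lambda_0$ for all $a\in\partial\mathbb D$.*
2. *For each $r\in(0,1]$, the map $a\mapsto\Phi_{a,r}w$ on $\partial\mathbb D$ is essential.*

*Proof.* Let $r_1=\sqrt d-d^{1/4}$ and $r_0=\vartheta_dr_1$. We claim that, as $d\to\infty$,
$$\Phi_{a,r}w\to F_a\quad\text{in }\mathbf H_{c_0}\qquad\text{for }r\in\{r_0,r_1\},\tag{4.1}$$
uniformly in $w$ and in $a\in\partial\mathbb D$.

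Assume this for the moment. With $r=r_1$, Lemma 4.2 gives $N(a,r_0)\le\Lambda_0$. With $r=r_0$, the map $a\mapsto\Phi_{a,r_0}w$ is essential. By Lemma 4.2, the views stay in $\mathcal G_{c_0}$ as $r$ decreases from $r_0$, and they vary continuously. Both conclusions follow. It remains to prove (4.1).

*Step 1: monotonicity in the second factor.* Extend $w$ by zero for $|x'|\ge R$. Let $\mathbf e(t)$ be the mean of $\int|\nabla w|^2dx'$ over $x''\in B_t^D$. Let $\mathbf j(t)$ be the mean of $\int|\partial_tw|^2dx'$ over $|x''|=t$, where $\partial_t$ is the radial derivative in $x''$.

Radial inner variations in $x''$ preserve the boundary values, since these vanish on $|x'|=R$. They give
$$t\int_{\mathbb R^p\times\partial B_t}\big(|\nabla w|^2-2|\partial_tw|^2\big)=\int_{\mathbb R^p\times B_t}\big(D|\nabla w|^2-2|\nabla_{x''}w|^2\big).$$
Hence $(t^2\mathbf e)'\ge2Dt\,\mathbf j$, and so
$$\mathbf e(t)\le\frac{R^2}{t^2}\mathbf e(R),\qquad\int_0^Rt\,\mathbf j(t)\,dt\le\frac{R^2}{2D}\mathbf e(R).\tag{4.2}$$
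A fixed number of coordinates of a uniform point of $B_R^D$ converge in total variation to independent standard Gaussians. Comparing $w$ with $F$ therefore gives
$$\mathbf e(R)\le\mathbf e_F+o(1),\qquad\text{where }\ \mathbf e_F=\int|\nabla F|^2dx'd\gamma(x'').\tag{4.3}$$

*Step 2: convergence in $L^2$.* Put $s=r/R_d$. Then $s\to1$, $s\le1$ and $s(R_d+1)\le R$. Define
$$W(x',x'')=\psi^+(x'')\,w(x',sx''),\qquad\psi^+(x'')=\min\{1,(R_d+1-|x''|)_+\}.$$
By (4.2) and Cauchy–Schwarz along rays, for $t<R$ the mean over unit vectors $\varpi\in\mathbb R^D$ of
$$\int|w(x',t\varpi)-F(x',R\varpi)|^2dx'$$
is at most $C\log(R/t)$.

Under the Gaussian measure on $\mathbb R^D$, we have $R^2/|x''|^2\to1$ in $L^1$ and $\psi^+\to1$ in probability. Thus $W\to F$ in $L^2(dx'\otimes\gamma)$. The same estimate shows that $|\nabla\psi^+|\,|w(x',sx'')|\to0$ in this space.

*Step 3: convergence of the energy.* The Gaussian measure on $\mathbb R^D$ is a mixture of the uniform measures on the balls $B_t$, where $t^2$ has the $\chi^2$ law with $D+2$ degrees of freedom. Under this law, $R^2/(st)^2\to1$ in $L^1$. By (4.2) and (4.3),
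$$\int_{s|x''|\le R}|\nabla w|^2(x',sx'')\,dx'd\gamma\le\mathbf e(R)\;\mathbb E\max\Big\{1,\frac{R^2}{s^2t^2}\Big\}\le\mathbf e_F+o(1).$$
So $W$ has energy at most $\mathbf e_F+o(1)$. The energy is a quadratic form by (2.1). Together with Step 2, this shows that $W\to F$ strongly in $W^{1,2}(dx'\otimes\gamma)$.

Finally, for $a=(a',0)$ we have
$$\Phi_{a,r}w(x',x'')=\psi(x',x'')\,W(a'+sx',x'').$$
The Gaussian density in $x'$ is bounded. The functions $\psi$ and $\nabla\psi$ are bounded and tend to $1$ and $0$ in probability. This proves (4.1). ∎

We choose $d_0$ so that, for $d\ge d_0$, Lemma 4.3 holds, $\Lambda_4+\epsilon_d<\Lambda$, and $\overline{B_{L+4}}\subset U$. From now on $d\ge d_0$ is fixed, and constants may depend on it.

## 5. The essential sphere forces a branch point

Let $V=B^d_{L+3}$, let $n\ge c_0$, and let $w$ be as in Lemma 4.3.

**Assumption 5.1.** We are given currents $T_k$ in $V\times\mathbb R^n$ and positive numbers $\delta_k\to0$ and $A_k$, with $A_k/\delta_k\to0$, such that:

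- $T_k$ is area-minimizing in a graph $\mathcal N_k$ as in Fact 2.3, of $C^4$ norm at most $A_k$;
- $T_k$ has degree two over $V$, and $|y|\le C\delta_k$ on its support;
- the images of $\|T_k\|$ under $(x,y)\mapsto(x,y/\delta_k)$ converge weakly to $\mu_{0,w}$.

**Lemma 5.2.** *For all large $k$, the set $\operatorname{Sing}_\alpha T_k$ contains a point over $\mathbb D$.*

We drop the index $k$ and take it to be large throughout. Put $\kappa=(A\delta)^{1/2}$, so that $A\ll\kappa\ll\delta$. Put $\theta=2^{-6}$ and $\chi(t)=(1-t^2)_+$.

### 5.1. The height function

For $a\in\mathbb D$ and $0<r\le2$, define
$$h(a,r)=\kappa^2r^4+\min_\ell\ r^{-d}\int\chi\Big(\frac{|(x-a,\ \ell(x)-\ell(a))|}{r}\Big)\operatorname{dist}^2\big((x,y),\operatorname{graph}\ell\big)\,d\|T\|.$$
The minimum is over affine maps $\ell:\mathbb R^d\to\mathbb R^n$ of slope at most one. Let $\ell_r$ be a minimizer. The function $h$ is positive and continuous, and
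$$h(a,s)\le(r/s)^dh(a,r)\qquad\text{for }s\le r.\tag{5.1}$$
We also set
$$E(a,r)=\frac{h(a,r)}{r^2},\qquad I(a,r)=\int_r^2E(a,s)^{1/2}\frac{ds}s,\qquad\beta(a,r)=E(a,r)^\eta+\frac{Ar}{E(a,r)^{1/2}}.$$
By (5.1), for $r\le1$ and fixed $\lambda\in(0,1)$,
$$E(a,r)^{1/2}\le CI(a,r),\qquad I(a,\lambda r)\le C_\lambda I(a,r).$$
The second term of $\beta$ is at most $A/\kappa$, which tends to zero.

**Lemma 5.3.** *Suppose $r\le1$ and $I(a,r)$ is small. Then $\ell_r$ has slope at most $C(I(a,r)+\delta)$. Move $(a,\ell_r(a))$ to the origin, rotate $\operatorname{graph}\ell_r$ to $\mathbb R^d$, and rescale by $1/r$. Then the part of $T$ originally over $B_{r/2}(a)$ satisfies the hypotheses of Fact 2.3, with $CE(a,r)$ in place of $E$.*

*Proof.* The projection of $\|T\|$ dominates Lebesgue measure. So, for $\lambda s\le s'\le s$,
$$\sup_{B_s(a)}|\ell_s-\ell_{s'}|\le C_\lambda\,s\,E(a,s)^{1/2}.\tag{5.2}$$
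Since $|y|\le C\delta$, the map $\ell_1$ has slope at most $C\delta$. Summing (5.2) over dyadic scales gives the slope bound.

The monotonicity formula gives uniform upper and lower bounds on the mass ratios of $T$. The lower bound and the smallness of $E(a,r)$ confine $\operatorname{Supp}T$ over $B_{r/2}(a)$ to a thin slab around $\operatorname{graph}\ell_r$. By compactness and the constancy theorem, the rescaled current is close, together with its mass, to the plane with multiplicity two. Finally, $A^2r^2\le E(a,r)$. ∎

### 5.2. Approximate convexity

**Lemma 5.4.** *Fix $\lambda\in(0,\theta)$. If $r\le1$ and $I(a,r)$ is small, there is a function $\bar h>0$ on $[\lambda r,\theta r]$ such that $\log\bar h$ is convex in $\log s$ and*
$$|h(a,s)-\bar h(s)|\le C_\lambda\,\beta(a,r)^{1/4}h(a,r).$$

*Proof.* Use the coordinates of Lemma 5.3, and write $E,\beta$ for $E(a,r),\beta(a,r)$. Let $f=\{f_1,f_2\}$ on $B_{2\theta}$ be given by Fact 2.3, and let $u$ be its average. Below, $s\in[\lambda,\theta]$, and constants depend on $\lambda$.

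*Step 1: first variations.* The mean curvature of the rescaled current is normal to it and bounded by $CAr$. Test the first variation with the fields $(0,\zeta(x))$, $(0,\varphi(x)y)$ and $(\xi(x),0)$, compactly supported in $x\in B_{2\theta}$. Expand the area element on the graph and use Fact 2.3(2). For test functions bounded in $C^1$, we get
$$\int\nabla u:\nabla\zeta=O(\beta E^{1/2}),\tag{5.3}$$
$$\sum_i\int Df_i:D(\varphi f_i)=O(\beta E),\tag{5.4}$$
$$\sum_i\int\big(|Df_i|^2\operatorname{div}\xi-2\,Df_i^{\,T}Df_i:D\xi\big)=O(\beta E).\tag{5.5}$$
The mean curvature contributes $O(Ar)$ to (5.3). It contributes $O(ArE^{1/2})$ to (5.4) and (5.5), because $|y|\le CE^{1/2}$ and the normal part of $(\xi,0)$ is $O(|Df|)$ on the graph.

*Step 2: removing the best plane.* By (5.2), the optimal planes at the scales $sr$ are graphs, in the new coordinates, of affine maps of size $O(E^{1/2})$. For all such planes, the argument of $\chi$ in the definition of $h$ equals $|x|/s+O(E^{1/2})$ on the support of $T$. Therefore
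$$r^{-2}h(a,sr)=\kappa^2r^2s^4+\min_{m\text{ affine}}s^{-d}\int\chi(|x|/s)\sum_i|f_i-m|^2+O(\beta E).$$
The minimizer $m_s$ is the weighted $L^2$ projection of $u$ onto affine maps. It has size $O(E^{1/2})$.

The coefficients of $m_s$ are integrals of $u$ against kernels that reproduce the value and gradient at $0$ of any harmonic function. The difference of the kernels for $s$ and $\theta$ annihilates harmonic functions. It is therefore the Laplacian of a $C^1$ function supported in $\overline{B_\theta}$. By (5.3), $m_s-m_\theta=O(\beta E^{1/2})$. With $g_i=f_i-m_\theta$, we obtain
$$r^{-2}h(a,sr)=\kappa^2r^2s^4+\mathsf H(s)+O(\beta E),\qquad\mathsf H(s)=s^{-d}\int\chi(|x|/s)\sum_i|g_i|^2.\tag{5.6}$$
The identities (5.4) and (5.5) also hold for $g$. Indeed, after integrating by parts, the extra terms either vanish or are instances of (5.3) with $\|\zeta\|_{C^1}=O(E^{1/2})$.

*Step 3: the frequency computation.* Write $\chi$ for $\chi(|x|/s)$, and let a prime denote $s\,d/ds$. Set
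$$\mathsf D=\tfrac14s^{2-d}\int\chi^2|Dg|^2,\qquad\mathsf S=s^{-d}\int\chi\sum_ig_i\cdot(Dg_i\,x),\qquad\mathsf Q=s^{-d}\int\chi\sum_i|Dg_i\,x|^2.$$
Then $\mathsf H'=2\mathsf S$ and $\mathsf S^2\le\mathsf H\mathsf Q$. Taking $\varphi=\chi^2/4$ and $\xi=\varphi x$ in (5.4) and (5.5) gives
$$\mathsf D=\mathsf S+O(\beta E),\qquad\mathsf D'=2\mathsf Q+O(\beta E).$$
All these quantities are $O(E)$. For $\widetilde{\mathsf H}=\mathsf H+\beta^{1/4}E$, it follows that
$$\big(\mathsf D/\widetilde{\mathsf H}\big)'\ge-C\beta^{1/2},\qquad(\log\widetilde{\mathsf H})'=2\mathsf D/\widetilde{\mathsf H}+O(\beta^{3/4}).$$
So $\log\widetilde{\mathsf H}$ is within $C\beta^{1/2}$ of a convex function of $\log s$. Adding $\kappa^2r^2s^4$ preserves logarithmic convexity, and (5.6) finishes the proof. ∎

### 5.3. Low frequency is inherited by smaller scales

Fix $b\ge2^{10}$ so large that $\theta^{-d}b^{2\Lambda_1}<(\theta b)^{2\Lambda_2}$.

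**Definition 5.5.** A scale $r\le1$ is **low** at $a$ if $h(a,r)<b^{2\Lambda_1}h(a,r/b)$. We also put
$$\nu(a,s)=\log_4\frac{h(a,s)}{h(a,s/2)}.$$

**Lemma 5.6.** *Suppose $I(a,r)$ is small and some $r'\in[r,1]$ is low at $a$. Then $\nu(a,s)\le\Lambda_3$ for all $s\in[r/b^2,r/b]$.*

*Proof.* We omit $a$. Here $o(1)$ denotes a quantity that tends to zero as $I(a,r)\to0$ and $k\to\infty$. Lemma 5.4 applies at all scales in $[r/b^2,1]$, and $\beta=o(1)$ there.

By (5.1) and the choice of $b$,
$$h(\theta r')<(\theta b)^{2\Lambda_2}h(r'/b),\qquad h(r'/b)>b^{-4}h(r').$$
Apply Lemma 5.4 at $r'$ with $\lambda=b^{-2}/2$. By convexity, the slope of $\log\bar h$ below the scale $r'/b$ is at most $2\Lambda_2+o(1)$. In particular $\bar h\ge C^{-1}h(r')$ there, so the additive error is negligible. Thus
$$\nu\le\Lambda_2+o(1)\quad\text{on }[r'/b^2,r'/b].\tag{5.7}$$

Next suppose that $\nu\le2$ at the scales $s,2s,\dots,s/\theta$. Then $h(s/\theta)$, $h(s)$ and $h(s/2)$ are comparable. Lemma 5.4 at the scale $s/\theta$, applied to $s/4$, $s/2$ and $s$, gives
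$$\nu(s/2)\le\nu(s)+C\beta(s)^{1/4}.\tag{5.8}$$

Given a scale in $[r/b^2,r/b]$, reach it by a dyadic sequence $s_0>s_1>\cdots$ with $s_0\in(r'/2b,r'/b]$. Suppose that $s_i$ is the first term with $\nu(s_i)>\Lambda_3$. Let $s_j$ be the last earlier term with $\nu(s_j)\le\Lambda':=(\Lambda_2+\Lambda_3)/2$. By (5.7) we have $j\ge8$, so (5.8) applies to $s_j,\dots,s_{i-1}$.

For $j<l<i$ we have $1<\Lambda'<\nu(s_l)\le\Lambda_3<2$. Moreover,
$$E(s_{l+1})=4^{1-\nu(s_l)}E(s_l),\qquad\frac{s_{l+1}^2}{E(s_{l+1})}=4^{\nu(s_l)-2}\frac{s_l^2}{E(s_l)}.$$
So both terms of $\beta(s_l)$ decrease geometrically. Summing (5.8) gives $\nu(s_i)\le\Lambda'+o(1)$, a contradiction. ∎

### 5.4. Views of a current

For $a\in\mathbb D$ and $r\le1$, put $\varrho=r/b$. Let $\ell^*$ be the affine map minimizing $\int|y-\ell^*(x)|^2$ with respect to the measure
$$\varrho^{-d}\chi\big(|x-a|/\theta\varrho\big)\,\|T\|.$$
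Let $\mu(a,r)$ be the image of this measure under
$$(x,y)\longmapsto\Big(\frac{x-a}{\varrho},\ \frac{y-\ell^*(x)}{h(a,\varrho)^{1/2}}\Big).$$
It depends continuously on $(a,r)$, in the metrizable space of finite measures with the narrow topology.

Given $C_0$ and $\sigma\in(0,\theta/4)$, let $\mathcal K$ be the set of measures $\chi(|x|/\theta)\mu_{u,v}$ for which $\{u\pm v\}$ is a Dirichlet minimizer on $B_{2\theta}$ and
$$|u|+|v|\le C_0,\qquad\int_{B_{\theta/2}}|v|^2\ge C_0^{-1},\qquad N_v(0,\sigma)\le\Lambda_4.$$
By Fact 2.2, $\mathcal K$ is compact. The measure determines $v|_{B_\sigma}$, continuously in $W^{1,2}$. By Lemma 4.2, the view $\Phi_{0,\sigma}v$ lies in $\mathcal G_n$.

By Dugundji's extension theorem [Du], this map on $\mathcal K$ extends to a continuous map $\Psi$ from all finite measures into $\mathbf H_n$. It sends a neighborhood of $\mathcal K$ into $\mathcal O_n$.

**Lemma 5.7.** *The constants $C_0,\sigma$ can be chosen so that the following holds. If $I(a_k,r_k)\to0$ and some scale in $[r_k,1]$ is low at $a_k$, then $\mu(a_k,r_k)$ subconverges to an element of $\mathcal K$.*

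*Proof.* Apply Lemma 5.3 and Fact 2.3 at the scale $\varrho=r_k/b$. The normalized maps $f/E^{1/2}$ subconverge to a Dirichlet minimizer $\{u\pm v\}$ with a uniform bound.

The rotations in Lemma 5.3 tend to the identity, and the heights are uniformly bounded after normalization. Hence
$$\mu(a_k,r_k)\to\chi(|x|/\theta)\mu_{u-m,v},$$
where $m$ is the first-order Taylor polynomial of $u$ at $0$.

By (5.6), along a further subsequence $h(a_k,s\varrho)/h(a_k,\varrho)$ converges to $\mathsf V(s)+\mathsf X(s)$ for $s\le\theta$, where
$$\mathsf V(s)=2s^{-d}\int\chi(|x|/s)|v|^2,\qquad\mathsf X(s)=\kappa_\infty^2s^4+2s^{-d}\int\chi(|x|/s)|u-m|^2$$
for some $\kappa_\infty\ge0$. Since $u-m$ is harmonic and vanishes to second order, $\mathsf X(\theta)\ge16\,\mathsf X(\theta/2)$.

Lemma 5.6 gives a uniform positive lower bound for $(\mathsf V+\mathsf X)(\theta/2)$. It also gives
$$\mathsf V(\theta)+(16-4^{\Lambda_3})\,\mathsf X(\theta/2)\le4^{\Lambda_3}\mathsf V(\theta/2).$$
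As $\Lambda_3<2$, it follows that $\mathsf V(\theta/2)$ is uniformly bounded below and $\mathsf V(\theta)\le4^{\Lambda_3}\mathsf V(\theta/2)$.

The spherical means of $|v|^2$ are nondecreasing. They grow by a factor of at least $4^{N_v(0,\sigma)}$ when a radius larger than $\sigma$ is doubled. Hence
$$\mathsf V(\theta)\ge4^{N_v(0,\sigma)}(1-C\sigma^d)\,\mathsf V(\theta/2).$$
For small $\sigma$ this gives $N_v(0,\sigma)\le\Lambda_4$. ∎

### 5.5. Concluding the proof of Lemma 5.2

For $a\in\mathbb D$, let
$$\mathcal J(a)=\{r\in(0,1]:\ I(a,r)<\delta^{1/2}\text{ and some scale in }[r,1]\text{ is low at }a\}.$$
This set is an interval. For fixed $r$, the condition $r\in\mathcal J(a)$ is open in $a$.

By Assumption 5.1, we have $E(a,1)^{1/2}+I(a,1)\le C\delta$. Moreover, for each fixed $r$,
$$\delta^{-2}h(a,r)\to2r^{-d}\int\chi(|x-a|/r)|w|^2\quad\text{uniformly in }a.$$
By Lemma 4.3(1), the scale $1$ is therefore low at every $a\in\partial\mathbb D$. So $1\in\mathcal J(a)$ on $\partial\mathbb D$.

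**Claim 5.8.** *For all large $k$, some $\mathcal J(a)$ is empty.*

Suppose this fails along a subsequence. A partition of unity gives a continuous function $r(a)\in\mathcal J(a)$ on $\mathbb D$, with $r=1$ on $\partial\mathbb D$. By Lemma 5.7, for large $k$ the continuous map
$$\mathbb D\ni a\longmapsto\Psi\big(\mu(a,r(a))\big)$$
takes values in $\mathcal O_n$.

On $\partial\mathbb D$, the measures $\mu(a,1)$ converge uniformly to $\chi(|x|/\theta)\mu_{0,v_a}$. Here $v_a=\tau(a)\,w(a+\cdot/b)$ for a positive continuous function $\tau$, and these limits lie in $\mathcal K$ by Lemma 5.7. So the boundary values of our map converge uniformly to
$$a\longmapsto\tau(a)\,\Phi_{a,\sigma/b}w.$$
This map is essential by Lemma 4.3(2). Thus for large $k$ an essential map extends over $\mathbb D$, which is absurd. The claim is proved.

*The tangent cone.* Take $a$ with $\mathcal J(a)=\emptyset$. Suppose $b^{-i}$ is the first low scale among $1,b^{-1},b^{-2},\dots$. Then
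$$E(a,b^{-j})\le C\delta^2b^{-2j(\Lambda_1-1)}\qquad\text{for }j\le i.$$
By (5.1), $I(a,b^{-i})\le C\delta$, so $b^{-i}\in\mathcal J(a)$. This is impossible. Hence none of these scales is low, and
$$E(a,s)\le C\delta^2s^{2(\Lambda_1-1)}\qquad\text{for all }s\le1.$$
By (5.2), the maps $\ell_s$ converge to an affine map $\ell_0$, with $|\ell_s-\ell_0|\le C\delta s^{\Lambda_1}$ on $B_s(a)$. By Fact 2.3(1), the support of $T$ over $B_{s/16}(a)$ lies within $C\delta s^{\Lambda_1}$ of $P=\operatorname{graph}\ell_0$.

Since $T$ has degree two, its unique tangent cone at $q=(a,\ell_0(a))$ is $P$ with multiplicity two. Since $\Lambda_1>1+\alpha$, the decay in Definition 1.1 holds.

*The point is singular.* Suppose $q$ is regular for infinitely many $k$. Let $S$ be the component of the regular set through $q$. It has multiplicity two.

By Almgren's theorem the singular set has zero $\mathcal H^{d-1}$ measure. So $[\![S]\!]$ has no boundary over $V$. Over a small ball about $a$, the current $T$ equals $2[\![S]\!]$. Hence $[\![S]\!]$ has degree one over $V$.

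The measures $\|T\|$ converge to twice Lebesgue measure on $V$. It follows that the mass of $T-2[\![S]\!]$ tends to zero locally, and that $S$ converges to $V$ with multiplicity one. By Allard's theorem [All] and elliptic estimates, $S$ is a single-valued graph over compact subsets of $V$, with $C^1$ norm $O(\delta)$.

The limit measure $\mu_{0,w}$ is then carried by a single-valued graph, so $w=0$ on $V$. This contradicts Lemma 4.3 and Fact 2.2(3). Thus $q\in\operatorname{Sing}_\alpha T$. ∎

## 6. Constructing the open sets

Fix $c\ge c_0$, and let $K_0=\overline U\times\overline{B_1^c}$. For small $\delta$, the graph of $\{\pm\delta F\}$ over $U$ is an integral current [DS2]. Its boundary $\Gamma_\delta$ lies in $\partial K_0$.

### 6.1. A Plateau problem near a double plane

**Lemma 6.1.** *Let $\delta\to0$, and let $T_\delta$ minimize Euclidean area with boundary $\Gamma_\delta$. Then $T_\delta$ has degree two over $U$, and $|y|\le C\delta$ on its support. Along a subsequence, the images of $\|T_\delta\|$ under $(x,y)\mapsto(x,y/\delta)$ converge over $U$ to $\mu_{0,w}$, for some $w$ as in Lemma 4.3.*

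*Proof.* By the convex hull property, $T_\delta$ lies in $\overline U\times\mathbb R^{c_0}$ and satisfies the height bound. Adding the graph of $\{\pm\delta F\}$ outside $U$ gives a current of degree two over every ball. For every Lipschitz $v$ equal to $F$ on $\partial U$,
$$\mathbf M(T_\delta)\le2|U|+\delta^2\int_U|\nabla v|^2+O(\delta^4).$$

Apply Fact 2.4 on a large ball. We obtain $f_\delta$, whose graph coincides with the extended current over a set $G_\delta$. The complement of $G_\delta$ has measure $O(\delta)$, carries mass $O(\delta)$, and contributes $O(\delta^2)$ to the energy of $f_\delta$. Expanding the area element gives
$$\tfrac12\int_{G_\delta\cap U}|Df_\delta|^2\le(1+o(1))\big(\mathbf M(T_\delta)-2|U|\big).$$

Thus $f_\delta/\delta$ is bounded in $W^{1,2}$. It subconverges in $L^2$ to a pair $\{u\pm w\}$ that equals $\{\pm F\}$ outside $U$, and the rescaled measures converge to $\mu_{u,w}$. The gradients restricted to $G_\delta$ have the same weak limit as the full gradients. Lower semicontinuity therefore gives
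$$\int_U\big(|\nabla u|^2+|\nabla w|^2\big)\le\int_U|\nabla v|^2 .$$
Lipschitz competitors are dense, by Fact 2.1. So $u=0$ and $w$ is a minimizer. ∎

### 6.2. Smoothing the boundary and closing up

In this subsection $\delta$ is fixed. Closeness of two currents means closeness of the currents, of their mass measures and of their supports, on a prescribed compact subset of the interior of $K_0$.

**Lemma 6.2.** *For any prescribed degree of closeness, the following hold.*

1. *There is a nonempty open set of smooth unknotted spheres in $\mathbb R^{d+c}$ all of whose minimizers are close to minimizers with boundary $\Gamma_\delta$.*
2. *Given $M$ and $[\Sigma]$ as in Theorem 1, there are an embedding $K_0\to M$ and a nonempty open set of metrics on $M$ with two properties. The metrics are as close as we wish to the Euclidean metric on $K_0$. All their minimizers in $[\Sigma]$ are, up to orientation, close to minimizers with boundary $\Gamma_\delta$.*

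*Proof.* (1) Choose smooth convex bodies $K_j$ decreasing to $K_0$. Push $\Gamma_\delta$ radially onto $\partial K_j$. The mass swept out tends to zero as $j\to\infty$. The resulting cycle bounds an integral current in the sphere $\partial K_j$.

We approximate this filling in the flat norm by an embedded disc. First approximate it by a simplicial chain. Replace the simplices, counted with multiplicity, by slightly smaller, mutually disjoint smooth discs. Then join these discs by thin bands compatible with the orientations. This is possible because the discs have codimension $c-1\ge2$ in $\partial K_j$.

We obtain smoothly embedded discs $\Delta_j\subset\partial K_j$ and currents $P_j$ with
$$\Gamma_\delta-\partial\Delta_j=\partial P_j,\qquad\mathbf M(P_j)\to0 .$$
If $T_j$ minimizes area with boundary $\partial\Delta_j$, then $T_j+P_j$ is a minimizing sequence for $\Gamma_\delta$. So $T_j$ subconverges to a minimizer for $\Gamma_\delta$, with convergence of mass. By the monotonicity formula, the supports converge locally in the interior of $K_0$.

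The same argument applies to all spheres sufficiently close to $\partial\Delta_j$. This proves (1).

(2) Fix a large $j$, and write $K=K_j$ and $\Delta=\Delta_j$. Let $m_\Delta$ be the least Euclidean mass of a current with boundary $\partial\Delta$. By convexity it is attained in $K$.

Let $S_0$ be a connected embedded representative of $[\Sigma]$. Place a neighborhood of $K$ in a chart of $M$ disjoint from $S_0$. Push the interior of $\Delta$ out of $K$, reverse its orientation, and join it to $S_0$ by a tube outside $K$. We obtain a connected oriented submanifold $S$ with $\partial S=-\partial\Delta$, which meets $K$ only along its boundary.

Choose a metric $g_0$ on $M$ that is Euclidean on $K$ and satisfies $\operatorname{vol}(S)>m_\Delta$.

By the constancy theorem, every integral cycle supported in $K\cup S$ has the form $lS+T'$. Here $l\in\mathbb Z$, the current $T'$ lies in $K$, and $\partial T'=l\,\partial\Delta$. Its class is $l[\Sigma]$.

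If such a cycle represents $[\Sigma]$, then $l\ne0$. If also $|l|\ge2$, its mass exceeds $\operatorname{vol}(S)+m_\Delta$. Therefore the cycles of least mass in $[\Sigma]$ supported in $K\cup S$ have $l=\pm1$, and $lT'$ solves the Euclidean Plateau problem for $\partial\Delta$.

Let $\phi\ge0$ be a smooth function with zero set exactly $K\cup S$, and put $g_i=(1+i\phi)g_0$. Consider minimizers in $[\Sigma]$ for metrics in sufficiently small neighborhoods of $g_i$. Their masses are at most $\operatorname{vol}(S)+m_\Delta+o(1)$. Their $g_0$-mass outside any neighborhood of $K\cup S$ tends to zero as $i\to\infty$.

Hence they subconverge, with their masses, to cycles of least mass in $[\Sigma]$ supported in $K\cup S$. The supports again converge locally in the interior of $K$. For large $i$, a small neighborhood of $g_i$ has the required properties. ∎

## 7. Conclusions and remarks

### 7.1. Proof of Theorems 1 and 2

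We first pass from a metric to an ambient submanifold. By Nash's theorem and its perturbative form [Gü], every metric $g'$ on $K_0$ close to the Euclidean metric $g_{\rm E}$ is induced by a map $\iota_{g'}:K_0\to\mathbb R^{n_0}$. The dimension $n_0$ is fixed, and these maps are uniformly bounded in $C^4$.

If $g$ is close enough to $g_{\rm E}$, depending on $\delta$, take $g'=g_{\rm E}+\delta^{-4}(g-g_{\rm E})$. Then
$$z\longmapsto\big(\sqrt{1-\delta^4}\,z,\ \delta^2\iota_{g'}(z)\big)$$
embeds $(K_0,g)$ isometrically as a graph of $C^4$ norm $O(\delta^2)$. This embedding preserves $\operatorname{Sing}_\alpha$. In the limit $\delta\to0$ it has no effect on the rescaled measures in Lemma 6.1.

Let $\delta_k\to0$. For each $k$, let $\Omega_k$ be the open set from Lemma 6.2(2), with a degree of closeness fine enough compared with $\delta_k$. Take any minimizers $T_k$ for metrics in $\Omega_k$. Restrict them to $B_{L+4}\times B^c_{1/2}$, orient them suitably, and embed them as above. By Lemma 6.1, a subsequence satisfies Assumption 5.1 with $n=c+n_0$. This remains true after horizontal translations tending to zero.

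Suppose that no $\Omega_k$ satisfies the conclusion of Theorem 1. Then we can choose the $T_k$ so that $\mathcal H^{d-p}(\operatorname{Sing}_\alpha T_k)=0$. The projection of this set to the coordinates $x''\in\mathbb R^{d-p}$ has Lebesgue measure zero.

So there are $z_k\to0$ in $\mathbb R^{d-p}$ such that $\operatorname{Sing}_\alpha T_k$ has no point over $\mathbb D+(0,z_k)$. Translating by $(0,-z_k)$ contradicts Lemma 5.2. This proves Theorem 1.

Theorem 2 follows in the same way from Lemma 6.2(1), with no ambient curvature. ∎

### 7.2. About the dimensions

The integers $p$, $d_0$ and $c_0$ come from obstruction theory and compactness, and we have not tried to make them small. We do not know the first pair $(d,c)$ in which branch points persist. In particular, our theorems do not decide Liu's conjectures [Li1] on generic smoothness in codimension two, or in dimensions three and four.

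### 7.3. About the order of contact

Lemma 3.3 holds for every $\Lambda$, with $J=\lceil256^\Lambda\rceil$. So the topological obstruction exists at every frequency. The restriction $\alpha<1$ comes from measuring height relative to planes, which cannot detect contact of order higher than two. We expect that measuring height relative to a center manifold gives persistent branch points of arbitrarily high order, but we have not proved this.
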